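\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\kk}{{\Bbbk}}
\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bL}{{\mathbf{L}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\fS}{{\mathfrak{S}}}
\newcommand{\one}{{\mathbf{1}}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\len}{\operatorname{len}}
\let\eps=\varepsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{A quasi-polynomial bound for Cartan invariants}
\author{Claude}
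\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Cartan invariants of an $\ell$-block of defect $d$ of any
finite group are at most $2^{C\ell^4d^2}$, with $C$ an absolute constant. For a
fixed prime they are thus quasi-polynomially bounded in the order of a defect
group, which gives a quantitative answer to Brauer's Problem~22. The proof
combines projective characters coming from Deligne--Lusztig theory with a
Scopes reduction for the isolated blocks of classical groups.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to estimate how fast the Cartan invariants of a
block can grow with its defect. We write $c(B)$ for the largest Cartan
invariant of a block $B$.

\begin{thm}\label{thm:main}
 There is an absolute constant $C$ such that, for every prime $\ell$ and every
 $\ell$-block $B$ of defect $d$ of a finite group,
 $$c(B)\le 2^{C\ell^4d^2}.$$
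 In particular $c(B)\le|D|^{C\ell^4\log_\ell|D|}$, where $D$ is a defect group
 of $B$.
\end{thm}

The question whether $c(B)$ is bounded in terms of $|D|$ goes back to Problem~22
of Brauer's list \cite{Br63}. The bound $c(B)\le|D|$ holds for $\ell$-solvable
groups, but Landrock \cite{La73} showed that it fails in general. Boundedness
was obtained for symmetric groups by Scopes \cite{Sc91} and for families of
unipotent blocks of classical groups over a fixed field by Hiss and Kessar
\cite{HK}, and D\"uvel \cite{Due04} reduced the question to quasi-simple groups.
A proof of Donovan's conjecture, which implies that some bound exists, has
recently been announced in \cite{OAI26}. That is a finiteness statement, and we
know of no earlier estimate for the rate of growth which is valid for all
blocks. Our argument does not use \cite{OAI26}.

\smallskip
The proof relies on the classification of the finite simple groups and has
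three stages.

\renewcommand{\descriptionlabel}[1]{\hspace{\labelsep}{\emph{#1}}}
\begin{description}[leftmargin=7mm,itemsep=3pt]
 \item[Step 1.] We bound the decomposition numbers of a finite reductive group
  exponentially in its number of roots. The idea of bounding them independently
  of $q$ through positivity properties of Deligne--Lusztig characters is due to
  Dudas \cite{Du13} and Dudas--Malle \cite{DM14}. We use it in the form
  established by Eteve \cite{Et24}, and independently by Zhu.
 \item[Step 2.] For classical groups we replace the rank by the weight of the
  block. We move the core by reflections as in \cite{Sc91,HK,DVV}, but we do
  not ask for Morita equivalences. A local argument shows that the functors
  involved kill no simple module, and that is enough. In this way we can treat
  all isolated blocks, including those with degenerate symbols, and continue
  until the rank is linear in the weight.
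 \item[Step 3.] We pass to arbitrary groups by a quantitative form of the
  reduction in \cite{Due04}, using the largest eigenvalue of the Cartan matrix
  as in \cite{KW93}.
\end{description}

Section~\ref{sec:methods} lists the known results that we need. Step~1 is
carried out in Section~\ref{sec:rank} and Step~2 in Section~\ref{sec:class}.
Section~\ref{sec:qs} deals with quasi-simple groups, and
Section~\ref{sec:all} completes the proof.

\smallskip
A block of defect $d$ has at most $\ell^{2d}$ simple modules. So a bound of the
same shape as in Theorem~\ref{thm:main} holds for
\begin{itemize}
 \item the dimension of the basic algebra of $B$,
 \item the Loewy length of $B$ and the number of arrows in its Ext-quiver,
 \item the composition length of the $\ell$-reduction of any $\chi\in\Irr(B)$.
\end{itemize}

\section{Methods}\label{sec:methods}

Let $\kk=\overline{\FF}_\ell$ and let $\nu$ be the $\ell$-adic valuation. All
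constants implied by the symbol $O$ are absolute. We identify blocks with their
idempotents, and write $d(B)$ for the defect of $B$. The $\ell$-reduction of a
character $\chi$ is denoted by $\chi^\circ$, and its composition length by
$\len\chi$. We put
$$\delta(B)=\max\{\len\chi\mid\chi\in\Irr(B)\}.$$
Two facts concern an arbitrary finite group $\Gamma$. The first is the theorem
of Brauer and Feit.
\renewcommand{\descriptionlabel}[1]{\hspace{\labelsep}{\bf#1}}
\begin{description}[leftmargin=7mm]
\item[(BF)] We have $|\Irr(B)|\le\ell^{2d(B)}$.
\item[(Src)] Let $D$ be a defect group of $B$ and $f\in(\kk\Gamma B)^D$ an
 idempotent with $\Br_D(f)\ne0$. Then $fS\ne0$ for every simple module $S$
 in~$B$.
\end{description}
Indeed, $f$ contains a source idempotent, and multiplication by a source
idempotent is a Morita equivalence \cite[\S6.4]{Li18}.

Now let $\bG$ be connected reductive in characteristic $p\ne\ell$, with
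Steinberg endomorphism $F$, Weyl group $W$ and dual group $\bG^*$. Groups of
$F$-fixed points are written in ordinary type, so $G=\bG^F$. A Levi subgroup is
\emph{split} if it is an $F$-stable Levi complement of an $F$-stable parabolic
subgroup. For a block $B$ of $G$ we set $\bar d(B)=d(B)-\nu(|Z(\bG)^F|)$.

Let $T_x$ be a maximal torus of type $x\in W$ and $\theta\in\Irr(T_x)$ of order
prime to $\ell$. Put $R_{x,\theta}=\sum_\eta R_{T_x}^G(\theta\eta)$, where
$\eta$ runs over the characters of $T_x$ of $\ell$-power order.
\begin{description}[leftmargin=7mm]
\item[(Tilt)] There are projective $\kk G$-modules $P_{x,\theta}$ such that
 every simple $\kk G$-module is a quotient of one of them. The character of
 $P_{x,\theta}$ is a sum of at most $2^{l(x)}$ terms $\pm R_{y,\theta'}$, with
 $(T_y,\theta')$ geometrically conjugate to $(T_x,\theta)$.
\end{description}
These are the tilting representations of \cite{Et24}. It is proved there, for
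all $F$ and all $\ell\ne p$, that they are projective and generate the derived
category. Their characters have one term $\pm R_{y,\theta'}$ for each standard
factor of the underlying tilting sheaf. The number of terms comes from the
construction of that sheaf \cite[\S2]{Et24}. It is a summand of the
push-forward of a free monodromic tilting sheaf, for which one may take a
convolution of $l(x)$ tilting sheaves attached to simple reflections
\cite{BeRi,Go21}. Each convolution at most doubles the number of standard
factors, and the push-forward of a standard object is standard or zero.

From now on in this section $Z(\bG)$ is connected and $[\bG,\bG]$ is simply
connected. Both properties pass to Levi subgroups.
\begin{description}[leftmargin=7mm]
\item[(Prod)] Let $[\bG,\bG]$ be the direct product of normal subgroups $\bL_j$
 which are permuted by $F$. Then multiplication $\prod_j\bL_jZ(\bG)\to\bG$ is
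 surjective on $F$-fixed points, with central kernel.
\end{description}
This holds because the kernel is a central torus. Each $\bL_jZ(\bG)$ has
connected centre. So characters and blocks of $G$ inflate to outer tensor
products, with one factor for each $F$-orbit on the $\bL_j$. Under inflation
$\bar d$ is additive, and $\delta$ is at most the product of its values on the
factors.

Let $s\in G^*$ be a semisimple $\ell'$-element. Its centraliser
$\bH=C_{\bG^*}(s)$ is connected, and $\cE_\ell(G,s)$ is a union of blocks.
Bonnaf\'e and Rouquier \cite{BR03} proved:
\begin{description}[leftmargin=7mm]
\item[(BR)] If $\bH$ lies in an $F$-stable Levi subgroup $\bL^*$, then each
 block in $\cE_\ell(G,s)$ has the same decomposition matrix and the same defect
 as some block in $\cE_\ell(L,s)$.
\end{description}
For the last two statements assume also that $\ell$ is odd, that all components
of $\bG$ are classical, and that $F$ defines an $\FF_q$-structure without
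triality. Let $\Phi$ be the cyclotomic polynomial whose index is the order of
$q$ modulo~$\ell$.
\begin{description}[leftmargin=7mm]
\item[(Jor)] The series $\cE(G,s)$ is a basic set for $\cE_\ell(G,s)$
 \cite{GH91}. The Jordan decomposition from $\cE(G,s)$ to the unipotent
 characters of $H$ commutes, up to sign, with Lusztig induction
 \cite[\S4.7]{GM20}.
\item[(Blk)] Under Jordan decomposition, the sets $\Irr(B)\cap\cE(G,s)$ for the
 blocks $B$ in $\cE_\ell(G,s)$ are the unipotent $\Phi$-Harish-Chandra series
 of $H$. Let $(\bK_H,\kappa)$ be the $\Phi$-cuspidal pair belonging to $B$, and
 $\bK^*$ the centraliser in $\bG^*$ of the Sylow $\Phi$-torus of
 $Z^\circ(\bK_H)$. Let $\bK\le\bG$ be dual to $\bK^*$, let $\lambda\in\cE(K,s)$
 correspond to $\kappa$, and let $b_K$ be its block. Suppose that $b_K$ has
 defect group $Z=Z(\bK)^F_\ell$. Then $C_G(Z)=K$ and $(Z,b_K)$ is a $B$-Brauer
 pair. The defect groups of $b_K$ as a block of $N_G(Z,b_K)$ are defect groups
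 of $B$, and have order $|Z|\,|W_H(\bK_H,\kappa)|_\ell$.
\end{description}
For (Blk) see \cite[Thm.~4.1, Lemma~4.16, Prop.~5.1]{CE99} and
\cite[Thm.~A]{KM15}, which extend the results of Fong and Srinivasan
\cite{FS}.

\section{Decomposition numbers for finite reductive groups}\label{sec:rank}

\begin{thm}\label{thm:rank}
 Let $\bG$ be connected reductive with $N$ positive roots, and $\ell\ne p$.
 Then $\len\chi\le32^N$ for all $\chi\in\Irr(G)$.
\end{thm}

\begin{proof}
By (Tilt), $\len\chi$ is at most the sum of the multiplicities of $\chi$ in the
characters of the $P_{x,\theta}$. A geometric conjugacy class contains at most
$|W|$ characters of a given torus, and each $R_T^G(\theta)$ has norm at most
$|W|^{1/2}$. Hence $|\langle\chi,R_{y,\theta'}\rangle|\le|W|^{3/2}$, and $\chi$
occurs in $P_{x,\theta}$ for at most $|W|^2$ pairs $(x,\theta)$. This gives
$\len\chi\le2^N|W|^{7/2}$. Finally $|W|\le2^N$, because an element of $W$ is
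determined by its set of inversions.
\end{proof}

\section{Decomposition numbers for classical groups}\label{sec:class}

In this section $\ell$ is odd, $Z(\bG)$ is connected, and $[\bG,\bG]$ is simply
connected of type $A$, $B$, $C$ or $D$, defined over $\FF_q$ without triality.
The small ranks, such as $D_1$ and $D_2$, are allowed. In type $A$ we write
$[\bG,\bG]^F=\SL_n(\eps q)$, with $\eps=-1$ for unitary groups, and assume that
$\ell\nmid\eps q-1$.

We assume that either $s$ is central, or $\bG$ is not of type $A$ and $\bH$ is
the connected stabiliser of an orthogonal decomposition of the natural module
of $\bG^*$ into two non-degenerate subspaces. This covers all isolated elements
\cite{Bo05}. Up to isogeny and a central torus, $H$ then has one or two
classical \emph{factors} over a field $\FF_Q$. Here $Q=q$, unless $F$
interchanges the two subspaces, in which case there is one factor and $Q=q^2$.

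\begin{thm}\label{thm:class}
 Under these assumptions, every block $B$ in $\cE_\ell(G,s)$ satisfies
 $$\log\delta(B)=O\big(\ell^4\,\bar d(B)^2\big).$$
\end{thm}

\subsection{Cores and weights}
In types $B,C,D$ let $e$ be the order of $Q^2$ modulo $\ell$. We speak of the
\emph{unitary case} if $Q^e\equiv-1\pmod\ell$. In type $A$ let $e\ge2$ be the
order of $\eps q$ modulo $\ell$, and speak of the unitary case if $\eps=-1$ and
$e$ is odd. All other cases are called \emph{linear}.

We recall the combinatorics from \cite[\S\S4.3--4.6]{GM20}. A $\beta$-set is a
subset of $\ZZ$ which contains all sufficiently negative integers and is bounded
above. Its elements are called beads. The unipotent characters of a factor are
labelled by $\beta$-sets $\Lambda$ in type $A$, and by pairs $\Lambda=(X,Y)$ of
$\beta$-sets in the other types. We remove the freedom of translation by fixing
the total charge. The pairs $\Lambda$ and $\tau\Lambda=(Y,X)$ label the same
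character $[\Lambda]$. If $\tau\Lambda=\Lambda$, then $[\Lambda]$ stands for a
sum of two irreducible characters, which are interchanged by the graph
automorphism. In type $A$ all mention of $\tau$ is to be ignored.

The \emph{core} of $\Lambda$ is obtained by removing as many $e$-hooks as
possible, or $e$-cohooks in the unitary case of types $B,C,D$. The number
removed is the \emph{weight}. The $\Phi$-Harish-Chandra series are given by the
cores up to $\tau$, except that each character of weight zero forms a series on
its own.

Let $w$ be the sum of the weights of $B$ in the factors of $H$. Then $\bK_H$
consists of the classical groups carrying the cores and of $w$ cyclic tori of
order divisible by $\ell$. The torus $Z^\circ(\bK_H)$ exceeds $Z^\circ(\bK^*)$
only by cores of type $D_1$ and, in the linear case with $Q=q^2$, by tori of
order $q^e\pm1$ in components of type $A_1$ of $\bK^*$. These have order prime
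to $\ell$. So $b_K$ has defect group $Z$ and (Blk) applies. The same is true
for the subgroups of $\bG$ used below. In particular
\begin{equation}\label{eq:w}
 w\le\bar d(B).
\end{equation}
If $w=0$, then $B$ has central defect and $\delta(B)=1$. We assume from now on
that $w\ge1$.

A label is determined by its core and an $h$-tuple of partitions whose total
size is the weight, where $h\le2\ell$ is the number of runners of the abacus.
There are at most $(2h)^v$ such tuples of size $v$. So for a given core up to
$\tau$, and a given weight $v\le w$, the sum of $[\Lambda]$ over all labels
$\Lambda$ has at most
$$A:=4(4\ell)^w$$
constituents, counted with multiplicity.

Let $\delta_0(B)$ be the maximum of $\len\chi$ over $\Irr(B)\cap\cE(G,s)$.

\begin{lem}\label{lem:basic}
 We have $\delta(B)\le(2A)^w\delta_0(B)$.
\end{lem}

\begin{proof}
Let $\chi\in\Irr(B)$. Then $\chi\in\cE(G,st)$ for an $\ell$-element $t\in H$.
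The centraliser of $t$ in $\bG^*$ is a Levi subgroup, with dual $\bG(t)$, and
$\chi=\pm R_{G(t)}^G(\hat t\zeta)$ for some $\zeta\in\cE(G(t),s)$ and a linear
character $\hat t$ of $\ell$-power order. Therefore
$\chi^\circ=\pm R_{G(t)}^G(\zeta)^\circ$. By (Jor), all constituents of
$R_{G(t)}^G(\zeta)$ lie in $\Irr(B)\cap\cE(G,s)$. It suffices to show that the
absolute values of their multiplicities add up to at most $(2A)^w$. By (Jor)
again, this is a question about Lusztig induction of unipotent characters from
$C_H(t)$ to $H$.

In each factor, $C_H(t)$ is the product of a smaller classical group and of
groups $\GL_m(z)$, with $z=\pm Q^j\equiv1\pmod\ell$. A unipotent character of
$\GL_m(z)$ has the form
$\pm\frac1{m!}\sum_\sigma\phi(\sigma)R_{T_\sigma}(1)$ with
$\phi\in\Irr(\fS_m)$, and $\frac1{m!}\sum_\sigma|\phi(\sigma)|\le1$. Each
$T_\sigma$ is a product of cyclic tori of order divisible by $\ell$. We induce
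along these tori one at a time. By Asai's hook formulas \cite[\S4.6]{GM20},
each such induction preserves the core up to $\tau$, raises the weight by a
fixed positive amount, and has coefficients of absolute value at most~2. The
final weights add up to $w$. So there are at most $w$ inductions, and each
multiplies the sum in question by at most $2A$.
\end{proof}

\subsection{The linear case}

\begin{prop}\label{prop:lin}
 In the linear case $\log\delta_0(B)=O(\ell^2w^2)$.
\end{prop}

\begin{proof}
Here $\bK_H$ lies in a split Levi subgroup $\bM$ of $\bH$ which, in a factor of
weight $v$, is the product of the group carrying the core with $\GL_{ev}(Q)$,
or with $\GL_{ev/2}(q^2)$ for unitary groups. The index of $W_M(\bK_H,\kappa)$
in $W_H(\bK_H,\kappa)$ is a power of~2. Let $\bL$ be the split Levi subgroup of
$\bG$ with $C_{\bL^*}(s)=\bM$ which has one general linear factor for each of
those of $\bM$. Then $[\bL,\bL]=\bL_0\times\bL_1$, where $\bL_0$ corresponds to
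the cores and $\bL_1$ is of type $A$ and rank at most $2\ell w$.

Let $B'$ be the block of $L$ belonging to $(\bK_H,\kappa)$. Let $U$ be the
unipotent radical of a parabolic subgroup of $G$ with Levi complement $L$, and
put $\iota_U=|U|^{-1}\sum_{u\in U}u$. We check that (Src) applies to
$f=B\iota_UB'$.

The data attached to $B'$ by (Blk) are $\bK'=\bK\cap\bL$, a character
$\lambda'$ of $K'$ with block $b_{K'}$, and the same group $Z$. Let $D$ be a
defect group of $b_{K'}$ as a block of $N_L(Z,b_{K'})$. Then $Z\le D$, and
$|D|=\ell^{d(B)}$ by (Blk). As $\bK_H\le\bK'^*$, we have
$R_{K'}^K(\lambda')=\lambda$. The only simple module in $b_{K'}$ affords
$\lambda'^\circ$, so $\iota_{U\cap K}b_{K'}$ lies in $\kk Kb_K$. Since
$(Z,b_K)$ is a $B$-Brauer pair and $(Z,b_{K'})$ is a $B'$-Brauer pair, it
follows that
$$\Br_Z(f)\,b_{K'}=\iota_{U\cap K}\,b_{K'}.$$
The image of the right hand side under $\Br_D$ is
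$\iota_{C_U(D)}\Br_D(b_{K'})$. It is non-zero because $U\cap K'=1$. So
$\Br_D(f)\ne0$. In particular $\Br_D(B)\ne0$, and $D$ is a defect group of $B$.

By (Src) we get $\len\chi\le\len(B'\,{}^*\!R_L^G\chi)$ for
$\chi\in\Irr(B)\cap\cE(G,s)$. The constituents of $B'\,{}^*\!R_L^G\chi$
correspond to characters $\kappa\otimes\mu$ of $M$, with $\mu$ a unipotent
character of the general linear part. We count them by restricting further to a
maximally split torus of that part. In a factor of weight $v$ this amounts to
removing at most $ev$ boxes, one at a time, so as to reach the core or its
image under $\tau$. So there are at most $4(\ell w)!$ constituents.

By (Prod), each constituent inflates to the product of a character of
$(\bL_0Z(\bL))^F$ of central defect with a character of $(\bL_1Z(\bL))^F$. The
first has irreducible reduction. The second has length $2^{O(\ell^2w^2)}$ by
Theorem~\ref{thm:rank}.
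\end{proof}

\subsection{Reflecting a core}
We now consider one factor of $H$ in the unitary case. For $j,m\in\ZZ$ we
define the position $(j,m)$, of height $m$ on runner $j$, as follows.
\begin{itemize}
 \item In types $B,C,D$ it is the integer $j+em$, taken in $X$ for even $m$ and
  in $Y$ for odd $m$. We put $h=2e$.
 \item For unitary groups it is the integer $2j+em$. We put $h=e\ge3$.
\end{itemize}
Then $(j+h,m)=(j,m+2)$. Removing an $e$-cohook, respectively an $e$-hook, moves
a bead from $(j,m)$ to $(j,m-1)$. So a core is a sequence $n=(n_j)_{j\in\ZZ}$
with $n_{j+h}=n_j-2$, runner $j$ being filled exactly at the heights below
$n_j$. We have $(\tau n)_{j+e}=n_j-1$, and call $n$ \emph{degenerate} if
$\tau n=n$. The numbers $k_j=n_{j+1}-n_j$ have period $h$, and their sum over a
period is $-2$.

A \emph{$j$-move} takes a bead from $(j+1,m)$ to $(j,m)$. Consider the split
Levi subgroup with a factor $\GL_r(Q)$, or $\GL_r(q^2)$ for unitary groups.
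Apply Harish-Chandra restriction to $[\Lambda]$ and take the coefficient of the
Steinberg character of that factor. By Howlett--Lehrer theory and Pieri's rule
the result is
\begin{equation}\label{eq:pieri}
 \sum_{\Lambda'}[\Lambda'],
\end{equation}
where $\Lambda'$ runs over the labels obtained from $\Lambda$ by $r$ moves of
pairwise different beads.

Let $n$ be a core of rank at least~3, and suppose that $k:=k_i>0$. If $n$ is
not degenerate, let $n'$ be obtained by interchanging $n_j$ and $n_{j+1}$ for
all $j\equiv i\pmod h$, and put $r=k$. If $n$ is degenerate, make this
interchange for all $j\equiv i\pmod e$, and put $r=2k$. In the latter case
$e\ge2$, since a degenerate core with $e=1$ has all $k_j=-1$. In both cases
$n'$ arises from $n$ by $r$ moves of different beads, and has positive rank.

For a unipotent character $\rho$ with core $n$, let $E\rho$ be the part with
core $n'$ or $\tau n'$ of the Steinberg coefficient just described. Its
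constituents have the same weight as $\rho$.

\begin{lem}\label{lem:move}
 Let $\rho$ have core $n$ and weight at most $w$.
 \begin{enumerate}
  \item[\rm(a)] The character $E\rho$ has at most $A$ constituents, counted
   with multiplicity.
  \item[\rm(b)] Suppose that $k\ge4w+2$, and that $n,n'$ are both degenerate or
   both non-degenerate. Then $E\rho$ is irreducible.
 \end{enumerate}
\end{lem}

\begin{proof}
Part~(a) follows from \eqref{eq:pieri} and the definition of $A$.

For (b), let $\Lambda$ be the label of $\rho$ with core $n$. Let $u_j$ be the
number of heights at which $\Lambda$ has a bead on runner $j$ and a gap on
runner $j+1$. The opposite pattern then occurs at $u_j+k_j$ heights. Two heights
of opposite patterns give a bead above a gap on one of the two runners. The
weight is the total number of such pairs, so
\begin{equation}\label{eq:u}
 u_j(u_j+k_j)\le w.
\end{equation}
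In particular $u_i=0$.

Let $\Lambda'$ occur in \eqref{eq:pieri}, and let $a_j$ be the number of
$j$-moves used, for $j$ modulo $h$. The core of $\Lambda'$ is $n+\partial a$,
where $(\partial a)_j=a_j-a_{j-1}$. As $\sum a_j=r$, this core determines $a$.
We write $\one_j$ for the indicator function of $j$ modulo $h$.

Suppose that $\Lambda'$ has core $n'$. Then $a=k\one_i$, or
$a=k(\one_i+\one_{i+e})$ in the degenerate case. Exactly $k$ beads admit an
$i$-move, and likewise for $i+e$ in the degenerate case. So $\Lambda'$ is
unique, and is obtained by interchanging runners. In the degenerate case this
interchange commutes with $\tau$, so $\Lambda'$ is $\tau$-fixed only if
$\Lambda$ is. If both are, the graph automorphism shows that each half of
$[\Lambda]$ is sent to one half of $[\Lambda']$. This settles the degenerate
case and the unitary groups.

It remains to show that $\Lambda'$ cannot have core $\tau n'$ when $n$ and $n'$
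are non-degenerate. Suppose it has. Then $\tau n-n=\partial g$, where
$g=a-k\one_{i+e}$ has sum zero. Applying $\tau$, we see that $g_j+g_{j+e}$ does
not depend on $j$, and hence is zero. Since $g_j\ge0$ for $j\not\equiv i+e$, we
obtain
$$g=c(\one_i-\one_{i+e}),\qquad a=c\one_i+(k-c)\one_{i+e}$$
with $0\le c\le k$. If $c=0$ then $n$ is degenerate, and if $c=k$ then $n'$ is.
So $0<c<k$. Evaluating $\tau n=n+\partial g$ at $i$ and $i+1$ gives
$$k_{i+e}=k+g_{i+1}-2g_i+g_{i-1}.$$

Let $e\ge2$. Then $k_{i+e}=k-2c$. The two kinds of moves involve disjoint pairs
of runners, so $u_{i+e}+k_{i+e}\ge k-c$, and thus $u_{i+e}\ge c$. Now
\eqref{eq:u} gives $w\ge c(k-c)\ge k-1$, which is false.

Let $e=1$. Then $-2-k=k-4c$, so there are $k-c=(k-1)/2>2w$ moves of type $i+1$.
Consider one of them, at height $m$. Since $\Lambda$ has a bead at $(i+2,m)$, we
have $m<n_{i+2}+w<n_i+w$. No bead moves twice, so $\Lambda$ has a gap at $(j,m)$
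for some $j\le i+1$. All such $j$ satisfy $n_j\ge n_i$, whence $m\ge n_i-w$. This
leaves at most $2w$ values for $m$, a contradiction.
\end{proof}

\subsection{The unitary case}
We keep $n,n',r$ as above, with $n$ the core of $B$ in one factor, and realise
$E$ by an exact functor.

Let $\bM\le\bH$ be the split Levi subgroup used in \eqref{eq:pieri}, with its
general linear factor chosen inside $\bK_H$. Let $\bL$ be the split Levi
subgroup of $\bG$ with one general linear factor and $C_{\bL^*}(s)=\bM$. Write
$[\bL,\bL]=\bL_0\times\bL_1$, where $\bL_1$ comes from the general linear
factor, and put $\bG'=\bL_0Z(\bL)$. The group $\bG'$ and the image of $s$ in
$\bG'^*$ again satisfy the assumptions of this section.

By \eqref{eq:pieri}, and the graph automorphism if $n$ is degenerate, we have
$E\kappa\ne0$. Choose a constituent $\kappa'$. It is $\Phi$-cuspidal and
defines a block $B'$ of $G'$ with the same weights as $B$.

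Let $\iota_U$ be defined as before, and let $\iota_s$ be the sum of the blocks
in $\cE_\ell(L,s)$. Let $\iota_\psi$ be the idempotent of a regular linear
character of a Sylow $p$-subgroup of $L_1$. The five factors of
$$f=B\,\iota_U\,\iota_s\,\iota_\psi\,B'$$
commute with each other and with $G'$. So multiplication by $f$ is an exact
functor from $B$ to $B'$. The Gelfand--Graev character contains exactly one
character from each Lusztig series, with multiplicity one, namely the one
corresponding to the Steinberg character. By (Prod) and (Jor), the functor
therefore acts on $\Irr(B)\cap\cE(G,s)$ as $E$.

\begin{lem}\label{lem:faithful}
 We have $fS\ne0$ for every simple module $S$ in $B$.
\end{lem}

\begin{proof}
Let $\bK,\lambda,b_K,Z$ be as in (Blk). Put $Y=N_G(Z,b_K)$, and let $D\ge Z$ be
a defect group of $b_K$ as a block of $Y$. In the unitary case
$\bK_0=[\bK,\bK]$ is a single classical group, and it is simple because $n$ has
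rank at least~3. It contains $\bL_1$ and the image of a cocharacter with
centraliser $\bL$.

We first show that $D$ centralises $\bK_0$. The group $Y$ induces on $\bK_0$
inner automorphisms and a graph automorphism of order at most~2. Moreover
$|Z(\bK_0)^F|$ is prime to $\ell$. So $C_Y(\bK_0)K_0$ is a normal subgroup of $Y$
of index prime to $\ell$, and is a central product over an $\ell'$-group. Hence
$D=C_D(\bK_0)\times(D\cap K_0)$. But $D\cap K=Z$, so $D\cap K_0=1$, as required.
It follows that $D\le C_L(\bL_1)=G'$, so $f$ is fixed by $D$.

Let $V$ be the simple module in $b_K$, which affords $\lambda^\circ$, and let
$\pi:\kk K\to\operatorname{End}(V)$ be its representation. We claim that
\begin{equation}\label{eq:pi}
 \pi({}^xa)=\pi(a)\qquad\text{for all }x\in D,\ a\in\kk K.
\end{equation}
For $g\in K$ the element ${}^xg\,g^{-1}$ lies in $Z(\bK)^F$, so it acts on $V$
as a scalar $\eta_x(g)$. Each $\eta_x$ is a homomorphism $K\to\kk^\times$. It is
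trivial on $Z(\bK)^F$, because $x$ stabilises $V$. Therefore $x\mapsto\eta_x$ is
a homomorphism from the $\ell$-group $D$ to the $\ell'$-group
$\operatorname{Hom}(K,\kk^\times)$. It is trivial, which proves \eqref{eq:pi}.

By \eqref{eq:pi}, $\pi$ vanishes on all relative traces from proper subgroups
of $D$. So its restriction to $(\kk K)^D$ factors through $\Br_D$. Now
$$\Br_Z(f)=\Br_Z(B)\,\iota_{U\cap K}\,\Br_Z(\iota_s)\,\iota_\psi\,\Br_Z(B').$$
The first factor acts on $V$ as the identity. The idempotent $\Br_Z(\iota_s)$
contains all blocks in $\cE_\ell(K\cap L,s)$, by \cite{BM89}. The data attached
to $B'$ by (Blk) are $\bK'=\bK\cap\bG'$, the character $\lambda'$ corresponding
to $\kappa'$, and the same group $Z$, since the new central torus has order
prime to $\ell$. As $\kappa'$ occurs in $E\kappa$, the $\kk K'$-module
$\iota_\psi\Br_Z(\iota_s)\iota_{U\cap K}V$ has a composition factor affording
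$\lambda'^\circ$. On this factor $\Br_Z(B')$ acts as the identity. Thus
$\pi(\Br_Z(f))\ne0$. Consequently $\Br_D(f)\ne0$, and (Src) applies.
\end{proof}

\begin{prop}\label{prop:uni}
 In the unitary case $\log\delta_0(B)=O(\ell^4w^2)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:faithful} we have $\len\chi\le\len(f\chi)$. So
Lemma~\ref{lem:move} gives $\delta_0(B)\le A\,\delta_0(B')$ in general, and
$\delta_0(B)\le\delta_0(B')$ in the situation of part~(b). We repeat this step
in each factor until the core has rank at most~2 or is a non-increasing
sequence.

Call $(i,j)$ an inversion of $n$ of size $n_j-n_i$ if $i<j$ and $n_i<n_j$. Up to
translation by multiples of $h$ there are finitely many. Interchanging two
adjacent entries with difference $k>0$ removes one inversion of size $k$ and
preserves the sizes of the others. So the process terminates.

Since $n_{j+h}=n_j-2$, there are at most $h^2(2w+1)$ inversions of size at most
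$4w+1$. Also, a degenerate core remains degenerate, so at most one step leads
from a non-degenerate core to a degenerate one. Hence part~(b) applies to all
but $O(\ell^2w)$ steps. The remaining steps contribute a factor
$A^{O(\ell^2w)}=2^{O(\ell^3w^2)}$.

If a core is non-increasing, its entries vary by at most~2 over a period. Its
lowest gap and its highest bead, viewed as integers, are then $O(e)$ apart, so
it has rank $O(e^2)$. The last group in the process therefore has semisimple
rank $O(\ell^2+\ell w)$. By Theorem~\ref{thm:rank}, its irreducible characters
have length $2^{O(\ell^4w^2)}$.
\end{proof}

Theorem~\ref{thm:class} follows from \eqref{eq:w}, Lemma~\ref{lem:basic} and
Propositions~\ref{prop:lin} and~\ref{prop:uni}.

\section{Cartan invariants for quasi-simple groups}\label{sec:qs}

\begin{thm}\label{thm:qs}
 Let $\Gamma$ be quasi-simple with centre of order prime to $\ell$, and $b$ an
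 $\ell$-block of $\Gamma$ of defect $d\ge1$. Then $\log c(b)=O(\ell^4d^2)$.
\end{thm}

\begin{proof}
Since $c(b)\le|\Gamma|$, we may disregard finitely many groups. This disposes of
the sporadic groups, the Tits group and the exceptional covering groups. If
$\Gamma$ is of Lie type in characteristic $\ell$, then $b$ has maximal defect
\cite[Ch.~6]{CE04}, and $|\Gamma|=\ell^{O(d)}$ by the order formula. In the
remaining cases it suffices, by (BF), to bound the decomposition numbers
of~$b$.

We use the following observation. Let $\Gamma\trianglelefteq\tilde\Gamma$, and
let $B$ be a block of $\tilde\Gamma$ covering $b$. Suppose that the restrictions
of simple $\kk\tilde\Gamma$-modules to $\Gamma$ have multiplicities at most $m$.
Every character in $b$ lies below one in $B$, so the decomposition numbers of
$b$ are at most $m\delta(B)$. One can take $m=1$ if
$\tilde\Gamma/\Gamma Z(\tilde\Gamma)$ is cyclic, and $m=4$ if it has order~4.

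\smallskip
\emph{Alternating groups.} Let $\tilde\Gamma$ be $\fS_n$ or, for odd $\ell$, a
double cover of it. A defect group $D$ of $B$ maps isomorphically onto a Sylow
$\ell$-subgroup of $\fS_{\ell w}$ for some $w$, see \cite[\S6.2]{JK81} and
\cite{Ca88}. Here $w\le d+1$. The preimage $\Gamma_0$ of $\fS_{n-\ell w}$ is a
normal subgroup of $C_{\tilde\Gamma}(D)$. Choose a block $b_0$ of $\Gamma_0$ with
$\Br_D(B)b_0\ne0$. The blocks in $\Br_D(B)$ have defect group $Z(D)$, so $b_0$
has defect zero. Let $\kappa$ be its character. By (Src) for $f=Bb_0$ and the
branching rule, all $\chi\in\Irr(B)$ satisfy
$$\len\chi\le\langle\chi|_{\Gamma_0},\kappa\rangle\le2^{\ell w}(\ell w)!\,.$$

\smallskip
\emph{Groups of Lie type in characteristic $p\ne\ell$.} Here $\Gamma$ is a
central quotient of $G_0=\bG_0^F$, with $\bG_0$ simple and simply connected.
Theorem~\ref{thm:rank} handles all groups of rank at most~8, so let $\bG_0$ be
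classical of larger rank. Choose a regular embedding $\bG_0\le\bG$, and a block
$B$ of $G$ covering the block of $G_0$ that dominates $b$. By the observation,
applied to $G_0$, it suffices to bound $\delta(B)$.

Put $a=\nu(\eps q-1)$ if $G_0=\SL_n(\eps q)$ and $\ell\mid\eps q-1$, and $a=1$
otherwise. As $|G:G_0|=|Z(\bG)^F|$, we have
$$\bar d(B)\le d+\nu(|Z(G_0)|)\le d+2a.$$
Let $B$ lie in $\cE_\ell(G,s)$. Apply (BR) with the smallest Levi subgroup
$\bL^*$ containing $\bH$, and then (Prod) with the simple components of $\bL$.
We obtain blocks $B_j$ of groups $G_j$, each with connected centre and with
simple, simply connected derived group of classical type. They belong to
isolated $\ell'$-elements $s_j$. Since $Z(\bG)\le Z(\bL)$, we have
$$\delta(B)\le\prod_j\delta(B_j),\qquad \sum_j\bar d(B_j)\le d+2a.$$

Suppose that $\ell=2$, or that $G_j$ is of type $\SL_{m}(\eps_jq_j)$ with
$\ell\mid\eps_jq_j-1$. Then $s_j$ is central and $\cE_\ell(G_j,s_j)$ is a single
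block, see \cite[Thm.~21.14]{CE04} and \cite{FS}. So $B_j$ has maximal defect.
By the order formula, the semisimple rank of $G_j$ is at most $\bar d(B_j)/a$.
If $a>1$, we use here that $\eps_jq_j$ is a power of $\eps q$, and then all $j$
are of this kind. Theorem~\ref{thm:rank} bounds $\delta(B_j)$ for these $j$, and
Theorem~\ref{thm:class} does so for all others. In each case
$$\log\delta(B_j)=O\big(\ell^4(\bar d(B_j)/a)^2\big).$$
The result follows, as $\sum_j\bar d(B_j)/a\le d+2$.
\end{proof}

\section{Cartan invariants for arbitrary groups}\label{sec:all}

Let $\varrho(B)$ be the largest eigenvalue of the Cartan matrix of $B$. By (BF),
\begin{equation}\label{eq:rho}
 c(B)\le\varrho(B)\le\ell^{2d(B)}c(B).
\end{equation}
Estimates of the following kind go back to Kiyota and Wada \cite{KW93}.

\begin{lem}\label{lem:normal}
 Let $\Gamma'\trianglelefteq\Gamma$, and let $B$ be a block of $\Gamma$ covering
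 the block $b$ of $\Gamma'$.
 \begin{enumerate}
  \item[\rm(a)] We have $c(B)\le|\Gamma:\Gamma'|\,c(b)$.
  \item[\rm(b)] If $\Gamma/\Gamma'$ is solvable, then
   $\varrho(B)\le\ell^{d(B)-d(b)}\varrho(b)$.
 \end{enumerate}
\end{lem}

\begin{proof}
Let $S$ be a simple module in $B$, lying above the simple module $T$ in $b$. Its
projective cover $P_S$ is a summand of the module induced from $P_T$. So
$P_S|_{\Gamma'}$ is a sum of at most $|\Gamma:\Gamma'|$ conjugates of $P_T$. This
gives~(a).

For (b) we may assume that the index is a prime. By the Fong--Reynolds theorem
we may also assume that $b$ is $\Gamma$-stable. The Perron--Frobenius
eigenvector of $b$ defines a positive, additive, $\Gamma$-invariant function $m$
on the modules in $b$, with $m(P_T)=\varrho(b)m(T)$ for all simple $T$. We
evaluate $m$ on modules in $B$ by restriction.

If the index is not $\ell$, then $P_S|_{\Gamma'}$ is the projective cover of
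$S|_{\Gamma'}$, so $m(P_S)=\varrho(b)m(S)$. If the index is $\ell$, then
$d(B)=d(b)+1$ and $m(P_S)\le\ell\,m(P_T)\le\ell\varrho(b)m(S)$. Since the vector
$(m(S))_S$ is positive, the bound for $\varrho(B)$ follows in both cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B$ be a block of $\Gamma$ of defect $d\ge1$. The reductions of Fong and of
K\"ulshammer--Puig preserve the Morita class and the defect. By
\cite[Prop.~6.1]{EL19} they allow us to assume that
\begin{itemize}
 \item every block of a normal subgroup covered by $B$ is $\Gamma$-stable, and
 \item a normal subgroup with a nilpotent block covered by $B$ lies in
  $Z(\Gamma)O_\ell(\Gamma)$.
\end{itemize}
Put $R=O_\ell(\Gamma)$, so that $|R|\le\ell^d$. Let $\Gamma_1,\ldots,\Gamma_t$ be
the components of $\Gamma$ and $E$ their product. Then the generalised Fitting
subgroup is $F^*(\Gamma)=Z(\Gamma)RE$.

Let $b$ be the block of $E$ covered by $B$. The group $E/Z(E)_\ell$ is the
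quotient of $\prod_i\Gamma_i/Z(\Gamma_i)_\ell$ by a central $\ell'$-subgroup. So
there are blocks $b_i$ of $\Gamma_i/Z(\Gamma_i)_\ell$, of defects $d_i$, such
that the Cartan matrix of $b$ is $|Z(E)|_\ell$ times the tensor product of those
of the $b_i$, and
$$d(b)=\nu(|Z(E)|)+\sum_id_i\le d.$$
If some $d_i$ were zero, then $B$ would cover a block of central defect of the
product of the conjugates of $\Gamma_i$. Such a block is nilpotent, against our
assumption. Hence all $d_i\ge1$, and $t\le d$.

Let $\Gamma'$ consist of the elements that centralise $R$ and normalise every
$\Gamma_i$. Then $E\le\Gamma'\trianglelefteq\Gamma$ and
$|\Gamma:\Gamma'|\le\ell^{d^2}d!$. The group $C_{\Gamma'}(E)$ centralises
$F^*(\Gamma)$, so it is abelian. The quotient $\Gamma'/EC_{\Gamma'}(E)$ embeds in
$\prod_i\Out(\Gamma_i)$, which is solvable. Thus $\Gamma'/E$ is solvable. By
Lemma~\ref{lem:normal} and \eqref{eq:rho},
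$$c(B)\le\ell^{d^2}d!\;\ell^{d-d(b)}\varrho(b)
      \le\ell^{d^2+d}d!\prod_i\varrho(b_i)
      \le\ell^{d^2+3d}d!\prod_ic(b_i).$$
Since $\sum_id_i^2\le d^2$, Theorem~\ref{thm:qs} gives
$\log c(B)=O(\ell^4d^2)$.
\end{proof}

\begin{rem}
The principal $2$-block of $\operatorname{Sz}(8)$ has $|D|=64$ and a Cartan
invariant equal to $160$, see \cite{La73}. Its tensor powers have
$c(B)>|D|^{1.2}$ and arbitrarily large defect. We do not know whether the
exponent $d^2$ in Theorem~\ref{thm:main} can be lowered to $d$, that is, whether
$c(B)$ is polynomially bounded in $|D|$ for fixed~$\ell$.
\end{rem}

\end{document}
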